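\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bR}{\mathbf R}
\newcommand{\bd}{\mathbf d}
\newcommand{\ex}{\mathsf e}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
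\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Next}{Next}

\begin{document}

\title{The Parabolic David--Semmes Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a parabolic Ahlfors $(n+2)$-regular measure on $\R^{d+1}$, $0\le n\le d-1$, whose parabolic Riesz transform is bounded on $L^2(\mu)$. We show that $\mu$ is parabolic uniformly rectifiable if and only if its support has big projections onto the time axis, and if and only if it has no weak tangent of two explicit degenerate types. It follows that the higher spatial dimension condition implies parabolic uniform rectifiability in codimension one, as conjectured by Hoffman and Jaye. This implication also holds in codimension two, and it fails in every higher codimension. With no geometric hypothesis, we show that at almost every point either the Jones square function is finite or there is a degenerate tangent measure.
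\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

David and Semmes \cite{DS1,DS2} asked whether an Ahlfors regular measure of integer dimension in Euclidean space must be uniformly rectifiable when its Riesz transform is bounded on $L^2$. Mattila, Melnikov and Verdera \cite{MMV} proved this in dimension one, and Nazarov, Tolsa and Volberg \cite{NTV} in codimension one. A recent preprint of OpenAI \cite{OA} treats the remaining cases. This paper is about the same question in parabolic space.

Fix integers $0\le n\le d-1$, and call $d-n$ the \emph{codimension}. The \emph{parabolic Riesz transform} $\mathcal R$ is the singular integral on $\R^{d+1}=\R^d\times\R$ with kernel
\[
K_n(X,t)=\frac{X}{t^{(n+3)/2}}\exp\Big(-\frac{|X|^2}{4t}\Big)\mathbf 1_{t>0}.
\]
In codimension one, $K_n$ is a multiple of the spatial gradient of the heat kernel. Parabolic uniform rectifiability, which goes back to Hofmann, Lewis and Nystr\"om \cite{HLN}, is a Carleson measure estimate for the squared $\beta_2$-numbers taken with respect to planes parallel to the time axis. All definitions are given in Section \ref{s:prelim}.

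Boundedness of $\mathcal R$ alone does not imply rectifiability. Hoffman and Jaye \cite{HJ} observed that it holds on the product of an $(n+1)$-plane with a Cantor set of times of dimension $1/2$. They introduced the \emph{higher spatial dimension condition} (HSDC), which says that a measure is rarely close to such products, and proved that the HSDC and the boundedness of \emph{all} admissible singular integrals imply parabolic uniform rectifiability. They conjectured that in codimension one the Riesz transform suffices \cite[Conjecture 1.3]{HJ}. Two partial results are known, both in every codimension. Hoffman \cite{H} treated $\Lip(1,1/2)$ graphs with small constant. Building on this, Hoffman, Hyde and Mourgoglou \cite[Theorem 1.3]{HHM} treated, for $n\ge1$, measures whose support admits bilateral approximation by unions of planes (BAUP).

Our main result identifies the exact obstruction in every codimension. Call an $(n+2)$-regular measure \emph{degenerate} if it is supported in one time slice $\R^d\times\{t\}$, or if it has the form $\cH^{n+1}|_W\times\gamma$, where $W\subseteq\R^d$ is an $(n+1)$-plane and $\gamma$ is a measure on the time axis.

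\begin{theorem}\label{t:main}
Let $0\le n\le d-1$, and let $\mu$ be a parabolic Ahlfors $(n+2)$-regular measure on $\R^{d+1}$ such that $\mathcal R$ is bounded on $L^2(\mu)$. The following are equivalent.
\begin{enumerate}
\item $\mu$ is parabolic uniformly rectifiable.
\item $\supp\mu$ has big projections onto the time axis.
\item No weak tangent of $\mu$ is degenerate.
\end{enumerate}
\end{theorem}

The kernel $K_n$ vanishes on $\{t=0\}$, so $\mathcal R$ is the zero operator on a measure supported in a time slice. From codimension three on, such a measure need not resemble any product. This determines the range in which the HSDC is the right hypothesis.

\begin{theorem}\label{t:HSDC}
If $d-n\le2$, then every parabolic Ahlfors $(n+2)$-regular measure $\mu$ on $\R^{d+1}$ which satisfies the $\ve$-HSDC for some $\ve>0$, and for which $\mathcal R$ is bounded on $L^2(\mu)$, is parabolic uniformly rectifiable. In particular, the conjecture of Hoffman and Jaye is true. The statement is false whenever $d-n\ge3$.
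\end{theorem}

The earlier geometric hypotheses all exclude degenerate weak tangents, as does the unilateral weak geometric lemma (WGL).

\begin{corollary}\label{c:main}
Let $\mu$ be as in Theorem \ref{t:main}. If $\supp\mu$ satisfies the BAUP or the WGL, or is an $n$-dimensional $\Lip(1,1/2)$ graph with any constant, then $\mu$ is parabolic uniformly rectifiable.
\end{corollary}

Thus the smallness assumption of \cite{H} can be dropped, although we use all components of $\mathcal R$ and \cite{H} uses only the transversal ones. In codimension one with $d\ge2$, Bortz, Hoffman, Hofmann, Luna Garc\'ia and Nystr\"om showed that $\mathcal R$ is bounded on parabolic uniformly rectifiable measures (see \cite[Corollary 4.9]{B1} and \cite{B2}). In that case Theorem \ref{t:main} shows that parabolic uniform rectifiability is equivalent to boundedness of $\mathcal R$ together with big projections onto the time axis. We do not address this converse bound in higher codimension.

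There is also a pointwise statement with no geometric hypothesis.

\begin{theorem}\label{t:pointwise}
Let $\mu$ be as in Theorem \ref{t:main}. For $\mu$-a.e.\ $x$, exactly one of the following holds: $\int_0^1\beta_\mu(x,r)^2\,dr/r<\infty$, or $\mu$ has a degenerate tangent measure at $x$.
\end{theorem}

Let us comment on the proof and its sources. The starting point is the scheme of \cite{OA}. One finds flat balls inside every ball, and propagates flatness to smaller scales by normalizing the height over a plane, bounding its fractional energy, and applying a Liouville theorem. That scheme draws on the flat cells and Riesz systems of \cite{NTV} and on reflectionless measures \cite{JN}. Blow-ups of normalized heights appear earlier in \cite{JNT} and, in parabolic space, in \cite{HJ}. Sections \ref{s:osc}--\ref{s:improve} adapt these ideas. The proofs are given in full, and no result of \cite{OA,H,HHM,HJ} is used in them.

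The Euclidean scheme breaks down at two points. First, flatness need not propagate. In Euclidean space a regular reflectionless measure on a plane has constant density. Here $\cH^n|_W\times\rho(t)\,dt$ is reflectionless for \emph{every} bounded $\rho$, and the Liouville argument requires $\rho$ to be constant. We use the entropy of Gaussian smoothings of $\mu$ to bound the number of scales with nonconstant density by the sum of the squared $\beta$-numbers. The resulting circularity is removed by a Lyapunov function and an absorption argument. Second, weak geometric lemmas do not imply parabolic uniform rectifiability (see \cite{B1,HHM}), so we must estimate the square function itself. For this we test $\mathcal R$ against functions of finite fractional energy, which makes the error in the flatness estimate square summable.

\subsection{Structure of the paper}
Section \ref{s:prelim} contains the definitions and states the main estimate, Theorem \ref{t:estimate}. In Section \ref{s:osc} we prove a Carleson estimate for the oscillation of the Riesz transform. Flat cubes are found in Section \ref{s:flat}, flatness is improved in Section \ref{s:improve}, and the density is controlled in Section \ref{s:density}. These are combined in Section \ref{s:sum} to prove Theorem \ref{t:estimate}. The results stated above are deduced in Section \ref{s:final}.

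\section{Preliminaries}\label{s:prelim}

\subsection{Notation and basic definitions}
Put $D=n+2$. We write points of $\R^{d+1}$ as $x=(X,t_x)$, $y=(Y,t_y)$, and set
\[
\|x\|=|X|+|t_x|^{1/2},\qquad \delta_rx=(rX,r^2t_x),\qquad \pi(x)=t_x.
\]
Open balls $B(x,r)$, distances, diameters and Lipschitz constants refer to the metric $\|x-y\|$. We use the cutoffs $\chi_r(x)=\min\{1,(2-\|x\|/r)_+\}$. A \emph{vertical $n$-plane} is a set $W\times\R$ with $W\subseteq\R^d$ an affine $n$-plane. The letter $V$ always denotes such a plane.

A Radon measure $\mu$ with support $E$, $\diam E>0$, is \emph{parabolic Ahlfors $D$-regular}, or simply \emph{regular}, with constant $C_0$ if
\[
C_0^{-1}r^D\le\mu(B(x,r))\le C_0r^D\qquad(x\in E,\ 0<r<\diam E).
\]
Then $\mu(B(x,r))\lesssim r^D$ for all balls. We use without comment that, for $a>0$,
\[
\int_{B(x,r)}\|x-y\|^{a-D}d\mu(y)\lesssim_a r^a,\qquad\int_{B(x,r)^c}\|x-y\|^{-a-D}d\mu(y)\lesssim_a r^{-a}.
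\]
We say that $\mathcal R$ is \emph{bounded on $L^2(\mu)$} with constant $C_1$ if the operators $\mathcal R_\ve f(x)=\int_{\|x-y\|>\ve}K_n(x-y)f(y)\,d\mu(y)$, $\ve>0$, have norm at most $C_1$. This is so when $\mu$ is Lebesgue measure on a vertical $n$-plane, since $K_n$ is smooth off the origin, homogeneous of degree $-D$, and odd in $X$ \cite{FR}.

\begin{definition}
For a regular measure $\mu$, let
\[
\beta_\mu(x,r)^2=\inf_V r^{-D-2}\int_{B(x,r)}\dist(y,V)^2\,d\mu(y).
\]
We call $\mu$ \emph{parabolic uniformly rectifiable} if
\begin{equation}\label{e:PUR}
\int_0^R\int_{B(x_0,R)}\beta_\mu(x,r)^2\,d\mu(x)\frac{dr}r\le CR^D\qquad(x_0\in E,\ 0<R<\diam E).
\end{equation}
We say that $E$ has \emph{big projections onto the time axis} if there is $c>0$ such that $\cL^1(\pi(E\cap B(x,r)))\ge cr^2$ for $x\in E$ and $0<r<\diam E$.
\end{definition}

A set of pairs $(x,r)$ is a \emph{Carleson set} if its indicator satisfies \eqref{e:PUR} in place of $\beta_\mu^2$. The \emph{WGL} holds if $\{\beta_\mu>\ve\}$ is a Carleson set for each $\ve>0$. The \emph{BAUP} holds if, for each $\ve>0$ and all $(x,r)$ outside a Carleson set, there is a union $U$ of vertical $n$-planes such that $E\cap B(x,r)$ lies within $\ve r$ of $U$ and $U\cap B(x,r)$ lies within $\ve r$ of $E$.

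\subsection{Weak tangents}
Convergence of measures means convergence against compactly supported continuous functions. It is induced by the metric $\bd=\sum_{j\ge1}2^{-j}\min\{1,F_j\}$, where
\[
F_R(\mu,\nu)=\sup\Big\{\Big|\int f\,d\mu-\int f\,d\nu\Big|:\Lip f\le1,\ \supp f\subseteq B(0,R)\Big\}.
\]
Let $\mu_{x,r}(A)=r^{-D}\mu(x+\delta_rA)$. A \emph{weak tangent} of $\mu$ is a limit of measures $\mu_{x_k,r_k}$ with $x_k\in E$ and $r_k/\diam E\to0$. The last condition is void if $E$ is unbounded. If $x_k=x$ and $r_k\to0$, the limit is a \emph{tangent measure at $x$}.

Let $\cM$ be the set of regular measures with constant $C_0$ whose support is unbounded and contains $0$. We use the following standard facts. The set $\cM$ is compact and contains all weak tangents of regular measures with constant $C_0$. Along a convergent sequence of such measures, the supports converge locally in the Hausdorff sense. If $\mu_k\to\nu$, $x_k\to x$ and $r_k\to r>0$, then $(\mu_k)_{x_k,r_k}\to\nu_{x,r}$. Hence a weak tangent of a weak tangent is a weak tangent.

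Let $\cZ\subseteq\cM$ consist of the degenerate measures, and let $\cF\subseteq\cM$ consist of the \emph{flat} measures $c\,\cH^n|_W\times\cL^1$. Both sets are compact and are preserved by $\nu\mapsto\nu_{x,r}$, $x\in\supp\nu$. We put
\[
\alpha(x,r)=\bd(\mu_{x,r},\cF).
\]

\begin{definition}\label{d:HSDC}
A \emph{product measure} is a regular measure $\cH^m|_W\times\gamma$ with $W\subseteq\R^d$ an $m$-plane and $m\ge n+1$. Following \cite{HJ}, $\mu$ satisfies the \emph{$\ve$-HSDC} if the pairs $(x,r)$ such that $F_1(\mu_{x,r},\nu)<\ve$ for some product measure $\nu$ form a Carleson set.
\end{definition}

The normalization of the distance plays no role in Theorem \ref{t:HSDC}. Its positive part uses only that no weak tangent is a product measure. The counterexample stays at a fixed distance from all measures invariant in a spatial direction.

\begin{lemma}\label{l:deg}
If $\nu\in\cZ$, then $\cL^1(\pi(\supp\nu))=0$ and $\beta_\nu(0,1)>0$.
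\end{lemma}

\begin{proof}
If $\nu=\cH^{n+1}|_W\times\gamma$, then $\gamma((t-r^2,t+r^2))\sim r$ for $t\in\supp\gamma$, so $\supp\gamma$ has dimension $1/2$. This proves the first claim. If $\beta_\nu(0,1)=0$, then $\nu|_{B(0,1)}$ is carried by a vertical $n$-plane. By the upper growth bound it is absolutely continuous with respect to Lebesgue measure on that plane, contrary to the first claim.
\end{proof}

\begin{lemma}\label{l:product}
If $\nu\in\cM$ has support $W\times T$, with $W$ a linear subspace of dimension $m\ge n+1$ and $T\subseteq\R$, then $\nu$ has a degenerate weak tangent.
\end{lemma}

\begin{proof}
Let $\gamma(I)=\nu(B_W\times I)$, where $B_W$ is the unit ball of $W$. Covering and packing $B_W$ by balls of radius $r\le1$ gives $\gamma((t-r^2,t+r^2))\sim r^{D-m}$ for $t\in T$. Thus $m\le D$. If $m=D$, then $T$ is discrete, and every tangent measure of $\nu$ is supported in a time slice. If $m=n+1$, then $\nu_0=\cH^m|_W\times\gamma$ has support $W\times T$ and gives mass $\sim r^D$ to balls of radius $r\le1$ centered there. Hence $\nu=g\nu_0$ with $g\sim1$. At a Lebesgue point of $g$, the tangent measures of $\nu$ are multiples of those of $\nu_0$, and so have the form $\cH^{n+1}|_W\times\gamma'$.
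\end{proof}

\begin{lemma}\label{l:avoid}
Let $\mathcal A$ be a Carleson set for $\mu$ and let $\nu$ be a weak tangent of $\mu$. Then there are $y\in\supp\nu$, $s>0$ and $(y_k,s_k)\notin\mathcal A$ such that $s_k/\diam E\to0$ and $\mu_{y_k,s_k}\to\nu_{y,s}$.
\end{lemma}

\begin{proof}
Let $\mu_{x_k,r_k}\to\nu$. If $\theta>0$ is small in terms of the Carleson constant, then $(E\cap B(x_k,r_k))\times(\theta r_k,r_k)$ contains a pair $(y_k,s_k)\notin\mathcal A$. Pass to a subsequence.
\end{proof}

\subsection{Christ--David cubes and the excess}
From here to the end of Section \ref{s:sum}, $\mu$ is regular with constant $C_0$ and $E=\supp\mu$ is unbounded. By \cite{Ch,HK}, after repeating generations, there are nested Borel partitions $\cD_j$, $j\in\mathbb Z$, of $E$ such that each $Q\in\cD_j$ has a center $x_Q\in E$ with
\[
E\cap B(x_Q,c\ell(Q))\subseteq Q\subseteq B(x_Q,\ell(Q)),\qquad\ell(Q)=2^{-j}.
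\]
Cubes of different generations are regarded as distinct. We write $\cD_k(Q)$ for the descendants of $Q$ with side length $2^{-k}\ell(Q)$, and $\cD(Q)=\bigcup_{k\ge0}\cD_k(Q)$.

Define the \emph{excess} by
\[
\ex(x,r)^2=\ex_\mu(x,r)^2=\inf_V\ r\int\frac{\dist(y,V)^2}{(r+\|y-x\|)^{D+3}}\,d\mu(y),\qquad\ex(Q)=\ex(x_Q,\ell(Q)).
\]
Comparing the weights, we see that $\beta_\mu\lesssim\ex\lesssim1$, that
\begin{equation}\label{e:step}
\tfrac12\ex(x,r)^2\le\ex(x,r/2)^2\le2^{D+2}\ex(x,r)^2,
\end{equation}
and that $\ex(y,s)\sim_L\ex(x,r)$ if $\|x-y\|\le Lr$ and $L^{-1}\le s/r\le L$. The infimum may be restricted to a compact family of planes, and the tails of the integral are uniformly small. So the infimum is attained, and $\nu\mapsto\ex_\nu(0,1)$ is continuous on $\cM$.

For $\lambda>0$, let $\cN=\cN(C_0,C_1,\lambda)$ be the class of those $\mu$ for which $\mathcal R$ is bounded on $L^2(\mu)$ with constant $C_1$ and
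\[
\bd(\mu_{x,r},\cZ)\ge\lambda\qquad\text{for all }x\in E,\ r>0.
\]
This class is invariant under translations, spatial rotations and rescaling. Our main estimate is the following.

\begin{theorem}\label{t:estimate}
If $\mu\in\cN$, then $\sum_{Q\in\cD(Q_0)}\ex(Q)^2\mu(Q)\le C\mu(Q_0)$ for every cube $Q_0$, where $C$ depends only on $d,n,C_0,C_1,\lambda$.
\end{theorem}

Implicit constants may depend on these five parameters. Further dependence is shown by subscripts.

\section{Oscillation of the Riesz transform}\label{s:osc}

\subsection{The pairing}
We work with the antisymmetric kernel
\begin{gather*}
K(x)=K_n(x)-K_n(-x)=XP(x),\\
P(X,t)=|t|^{-(n+3)/2}\exp\Big(-\frac{|X|^2}{4|t|}\Big),
\end{gather*}
where $P(X,0)=0$. Off the origin, $P$ is even, smooth and homogeneous of degree $-D-1$, and it is positive exactly where $t\ne0$. In particular $P(x)\lesssim\|x\|^{-D-1}$, and $|P(x-h)-P(x)|\lesssim\|h\|\|x\|^{-D-2}$ for $\|h\|\le\|x\|/2$. The kernel $K$ obeys the same bounds with $D$ replaced by $D-1$.

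For compactly supported Lipschitz $f,g$, the integral
\[
\Lambda(f,g)=\frac12\iint K(x-y)\big(g(x)f(y)-g(y)f(x)\big)\,d\mu(x)d\mu(y)
\]
converges absolutely. It is the limit of $\int g\,\mathcal R_\ve f\,d\mu-\int f\,\mathcal R_\ve g\,d\mu$ as $\ve\to0$, so
\begin{equation}\label{e:Lambda}
|\Lambda(f,g)|\le2C_1\|f\|_{L^2(\mu)}\|g\|_{L^2(\mu)}\qquad\text{if }\mu\in\cN.
\end{equation}

A \emph{test function for $\mu$} is a compactly supported Lipschitz function $\varphi$ with $\int\varphi\,d\mu=0$. For such $\varphi$ put
\[
\bR_\mu(\varphi)=\lim_{T\to\infty}\Lambda(\chi_T,\varphi).
\]
Suppose $\supp\varphi\subseteq B(x_0,r)$. Replacing $K(x-y)$ by $K(x-y)-K(x_0-y)$ for distant $y$ shows that the limit exists, and that
\begin{equation}\label{e:tail}
|\bR_\mu(\varphi)-\Lambda(\chi,\varphi)|\lesssim\frac rR\|\varphi\|_{L^1(\mu)}
\end{equation}
whenever $R\ge2r$ and $0\le\chi\le1$ is a compactly supported Lipschitz function equal to $1$ on $B(x_0,R)$. We call $\mu$ \emph{reflectionless} if $\bR_\mu(\varphi)=0$ for all test functions.

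For $s>0$, split $P=P_s+P^s$ with $P_s=\chi_sP$, and put
\[
L^s_\mu\varphi(y)=\int(\varphi(y)-\varphi(x))P^s(x-y)\,d\mu(x).
\]
If $\varphi$ is a test function supported in $B(0,R)$, the same cancellation gives
\begin{equation}\label{e:Ls}
|L^s_\mu\varphi(y)|\lesssim_{s,R}|\varphi(y)|+\|\varphi\|_{L^1(\mu)}(1+\|y\|)^{-D-2}.
\end{equation}
Let $f(x)=v\cdot X+a$ with $v\in\R^d$ and $a\in\R$. Then $v\cdot K(x-y)=(f(x)-f(y))P(x-y)$, and we have the basic identity
\begin{equation}\label{e:identity}
\begin{split}
v\cdot\bR_\mu(\varphi)={}&\frac12\iint(f(x)-f(y))(\varphi(x)-\varphi(y))P_s(x-y)\,d\mu\,d\mu\\
&+\int f\,L^s_\mu\varphi\,d\mu.
\end{split}
\end{equation}
Indeed, for large $T$ the contribution of $P_s$ to $v\cdot\Lambda(\chi_T,\varphi)$ is the first term. The contribution of $P^s$ is $\int f\varphi\,P^s*(\chi_T\mu)\,d\mu-\int f\chi_T\,P^s*(\varphi\mu)\,d\mu$, which tends to the second term by dominated convergence.

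\begin{lemma}\label{l:conv}
Let $\mu_k\to\nu$ in $\cM$ and let $\varphi$ be a test function for $\nu$. There are $a_k\to0$ such that $\varphi_k=\varphi-a_k\chi_1$ is a test function for $\mu_k$. For each $s>0$ we have $L^s_{\mu_k}\varphi_k\to L^s_\nu\varphi$ locally uniformly. Moreover $\bR_{\mu_k}(\varphi_k)\to\bR_\nu(\varphi)$.
\end{lemma}

\begin{proof}
Take $a_k=\int\varphi\,d\mu_k/\int\chi_1\,d\mu_k$. The second claim holds because $P^s$ is Lipschitz and $O((1+\|x\|)^{-D-1})$. In \eqref{e:identity}, the first term is $O(s)$ uniformly in $k$, and the second converges for fixed $s$ by \eqref{e:Ls}. Let $k\to\infty$ and then $s\to0$.
\end{proof}

In particular, weak tangents of reflectionless measures are reflectionless.

\subsection{A Carleson estimate}
Define the energy
\[
\cE(\varphi)=\cE_\mu(\varphi)=\iint\frac{|\varphi(x)-\varphi(y)|^2}{\|x-y\|^{D+1}}\,d\mu(x)d\mu(y),
\]
and let $\cE(\varphi;B)$ be the same integral over $B\times B$. For a compactly supported Lipschitz function, $\cE(\varphi)$ is bounded in terms of the support and the Lipschitz constant. If $B$ has radius $r$ and is centered on $E$, and $\varphi_B$ is the $\mu$-average of $\varphi$ on $B$, then
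\begin{equation}\label{e:poincare}
\int_B|\varphi-\varphi_B|^2d\mu=\frac1{2\mu(B)}\iint_{B\times B}|\varphi(x)-\varphi(y)|^2d\mu\,d\mu\lesssim r\,\cE(\varphi;B).
\end{equation}
The \emph{oscillation} is the scale invariant quantity
\[
\omega(x,r)=\omega_\mu(x,r)=\sup r^{-D/2}|\bR_\mu(\varphi)|,
\]
where the supremum is over test functions with $\supp\varphi\subseteq B(x,r)$ and $r\cE(\varphi)\le1$. By definition,
\begin{equation}\label{e:mono}
\omega(x,r)\le(R/r)^{(D+1)/2}\omega(y,R)\qquad\text{if }B(x,r)\subseteq B(y,R).
\end{equation}
The next estimate is a version of the Riesz system bound of \cite[Section 14]{NTV}, for a larger class of test functions.

\begin{proposition}\label{p:osc}
If $\mu\in\cN$ and $A\ge1$, then for every cube $Q_0$,
\[
\sum_{Q\in\cD(Q_0)}\omega(x_Q,A\ell(Q))^2\mu(Q)\lesssim_A\mu(Q_0).
\]
\end{proposition}

\begin{proof}
Constants in this proof depend on $A$. For each $Q\in\cD(Q_0)$, let $\varphi_Q$ be any test function supported in $B_Q=B(x_Q,A\ell(Q))$ with $A\ell(Q)\cE(\varphi_Q)\le1$. We must show that $\sum_Q|\bR_\mu(\varphi_Q)|^2\lesssim\mu(Q_0)$. By \eqref{e:poincare}, $\|\varphi_Q\|_{L^2(\mu)}\lesssim1$.

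We first prove that, for finitely supported coefficients $a_Q$,
\begin{equation}\label{e:bessel}
\Big\|\sum_Qa_Q\varphi_Q\Big\|_{L^2(\mu)}^2\lesssim\sum_Qa_Q^2.
\end{equation}
Let $f_j=\sum_{Q\in\cD_j}a_Q\varphi_Q$ and $A_j^2=\sum_{Q\in\cD_j}a_Q^2$. The balls $B_Q$, $Q\in\cD_j$, have bounded overlap, so $\cE(f_j)\lesssim2^jA_j^2$. For $k\ge j$, the zero mean of $\varphi_Q$ and \eqref{e:poincare} give
\begin{align*}
\Big|\int f_jf_k\,d\mu\Big|&\lesssim\sum_{Q\in\cD_k}|a_Q|\big(2^{-k}\cE(f_j;B_Q)\big)^{1/2}\\
&\lesssim A_k\big(2^{-k}\cE(f_j)\big)^{1/2}\lesssim2^{-(k-j)/2}A_jA_k.
\end{align*}
Summing over $j$ and $k$ proves \eqref{e:bessel}.

Let $\chi=\chi_{4A\ell(Q_0)}(\cdot-x_{Q_0})$. By \eqref{e:Lambda}, there is $h\in L^2(\mu;\R^d)$ with $\|h\|_{L^2(\mu)}^2\lesssim\mu(Q_0)$ and $\Lambda(\chi,\varphi)=\int h\varphi\,d\mu$. By \eqref{e:tail},
\[
|\bR_\mu(\varphi_Q)|^2\lesssim\Big|\int h\varphi_Q\,d\mu\Big|^2+\frac{\ell(Q)^2}{\ell(Q_0)^2}\mu(Q).
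\]
The first terms sum to $O(\mu(Q_0))$ by \eqref{e:bessel} and duality. The second terms form a geometric series.
\end{proof}

\section{Existence of flat cubes}\label{s:flat}

The goal of this section is the following.

\begin{proposition}\label{p:flat}
For each $\delta>0$ there is $M=M(\delta)$ such that, if $\mu\in\cN$ and $Q$ is a cube, then $\ex(Q')\le\delta$ for some $Q'\in\cD_j(Q)$ with $1\le j\le M$.
\end{proposition}

We use a touching point argument, in the spirit of \cite{Vi} and \cite{NTV}.

\begin{lemma}\label{l:annuli}
If $\nu\in\cM$ is reflectionless, then $|\int K(\chi_R-\chi_r)\,d\nu|\lesssim1$ for all $0<r<R$.
\end{lemma}

\begin{proof}
Let $\psi_r=\chi_r/\int\chi_r\,d\nu$. The size and Lipschitz bounds give $|\Lambda(\chi_{4r},\psi_r)|\lesssim1$. For $x\in\supp\psi_r$ and $\|y\|\ge4r$, we have $K(x-y)=-K(y)+O(r\|y\|^{-D-1})$. Hence, for large $T$,
\[
\Lambda(\chi_T,\psi_r)=-\int K(\chi_T-\chi_{4r})\,d\nu+O(1).
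\]
Subtract the same formula for $\psi_R$, let $T\to\infty$, and use $\bR_\nu(\psi_r-\psi_R)=0$. This proves the claim for the radii $4r$ and $4R$.
\end{proof}

\begin{lemma}\label{l:touch}
A reflectionless measure in $\cM$ has a weak tangent which is either degenerate or supported in a vertical $n$-plane.
\end{lemma}

\begin{proof}
Suppose that no weak tangent is degenerate. Choose a weak tangent $\nu$ and a linear subspace $W\subseteq\R^d$ with $\supp\nu\subseteq W\times\R$, so that $\dim W$ is as small as possible. If $\dim W\le n$ we are done, so assume $\dim W\ge n+1$. By Lemma \ref{l:product}, $\supp\nu$ is not of the form $W\times T$. Thus there are $X_0,X_1\in W$ and $t_0\in\R$ with $(X_0,t_0)\notin\supp\nu$ and $(X_1,t_0)\in\supp\nu$.

Let $x_*=(X_*,t_*)$ minimize $|X-X_0|^2+A|t-t_0|$ on $\supp\nu$. Then $|t_*-t_0|\le|X_1-X_0|^2/A$. For large $A$ this forces $X_*\ne X_0$, because $\supp\nu$ is closed and omits $(X_0,t_0)$. Put $v=X_*-X_0\in W\setminus\{0\}$ and replace $\nu$ by $\nu_{x_*,1}$. Minimality gives
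\[
2\,v\cdot Y\ge-|Y|^2-A|t_y|\qquad\text{for all }y\in\supp\nu.
\]
So the negative part of $(v\cdot Y)P(y)$ is $O(\|y\|^{1-D})$ on $\supp\nu$, and it is $\nu$-integrable near $0$. By Lemma \ref{l:annuli} with $R=1$ and $r\to0$, the positive part is integrable near $0$ as well.

Let $\nu'$ be a tangent measure of $\nu$ at $0$. Since $|v\cdot Y|P(y)$ is homogeneous of degree $-D$ and $\nu$-integrable near $0$, its $\nu'$-integral over each annulus centered at $0$ vanishes. Therefore
\[
\supp\nu'\subseteq\{v\cdot Y=0\}\cup\{t_y=0\}.
\]
If some $y\in\supp\nu'$ has $v\cdot Y\ne0$, then the tangent measures of $\nu'$ at $y$ are supported in a time slice, which we have excluded. Otherwise $\supp\nu'\subseteq(W\cap v^\perp)\times\R$, contrary to the choice of $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Suppose not. Then there are $\mu_k\in\cN$ and cubes $Q_k$ for $\mu_k$ such that $\ex(Q')>\delta$ whenever $Q'\in\cD_j(Q_k)$ and $1\le j\le k$. By Proposition \ref{p:osc} with $A=1$, for large $k$ there is $R_k\in\cD_j(Q_k)$ with $k/3\le j\le2k/3$ and $\omega(x_{R_k},\ell(R_k))^2\lesssim1/k$. Let $r_k=\ell(R_k)/\log k$, and pass to a subsequence such that $\nu_k=(\mu_k)_{x_{R_k},r_k}\to\nu$. By \eqref{e:mono}, $\omega_{\nu_k}(0,R)\to0$ for each $R$. So $\nu$ is reflectionless by Lemma \ref{l:conv}.

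Fix $y\in\supp\nu$ and $s>0$. Then $\nu_{y,s}=\lim(\mu_k)_{y_k,sr_k}$ for some $y_k\in\supp\mu_k$ with $\|y_k-x_{R_k}\|=O(r_k)$. For large $k$ we have $y_k\in R_k$ and $2^{-k}\ell(Q_k)\le sr_k\le\ell(R_k)/2$. Comparing with the cube of side length about $sr_k$ which contains $y_k$, we obtain $\ex_\nu(y,s)\gtrsim\delta$. Also $\bd(\nu_{y,s},\cZ)\ge\lambda$. Both bounds pass to all weak tangents of $\nu$, and this contradicts Lemma \ref{l:touch}.
\end{proof}

\section{Improvement of flatness}\label{s:improve}

In this section we show that the excess decays at scales where $\mu$ is close to a flat measure of constant density.

\begin{proposition}\label{p:improve}
There is $A\ge1$ such that, if $\mu\in\cN$, $x\in E$ and $\alpha(x,r)\le1/A$, then
\[
\ex(x,r/2)^2\le\tfrac34\ex(x,r)^2+A^{2D+2}\omega(x,Ar)^2.
\]
\end{proposition}

\subsection{An energy estimate}
The kernel $P$ does not see pairs of points in the same time slice. The next lemma shows that this causes no loss in the class $\cN$.

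\begin{lemma}\label{l:chain}
If $\mu\in\cN$, then $\cE(\psi)\lesssim\iint|\psi(x)-\psi(y)|^2P(x-y)\,d\mu\,d\mu$ for every Borel function $\psi$.
\end{lemma}

\begin{proof}
There is $c>0$ such that each ball $B(x,r)$, $x\in E$, contains $z\in E$ with $|t_z-t_x|\ge cr^2$. Otherwise there are $\mu_k\in\cN$ and balls $B(x_k,r_k)$ for which this fails with $c=k^{-4}$. A subsequence of $(\mu_k)_{x_k,r_k/k}$ then converges to a measure supported in $\{t=0\}$, contrary to the definition of $\cN$.

It follows that, for a large constant $L$, the set
\[
Z(x,r)=\{z\in B(x,Lr):|t_z-t_x|\ge2r^2\}
\]
contains a ball of radius $r$ centered on $E$. If $y\in B(x,r)$ and $z\in Z(x,r)$, then $|t_z-t_y|\ge r^2$ and $r\le\|y-z\|\le(L+1)r$, so $P(y-z)\gtrsim r^{-D-1}$. This includes the case $y=x$. Average the inequality
\[
|\psi(x)-\psi(y)|^2\le2|\psi(x)-\psi(z)|^2+2|\psi(y)-\psi(z)|^2
\]
over $z\in Z(x,r)$ and integrate in $x$ and $y$. We get
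\begin{multline*}
r^{-D-1}\iint_{\|x-y\|<r}|\psi(x)-\psi(y)|^2d\mu\,d\mu\\
\lesssim\iint_{r\le\|x-z\|\le(L+1)r}|\psi(x)-\psi(z)|^2P(x-z)\,d\mu\,d\mu.
\end{multline*}
Now sum over $r=2^j$, $j\in\mathbb Z$.
\end{proof}

Write $\|f\|_{*,\mu}^2=\int|f|^2(1+\|y\|)^{-D-3}d\mu$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:star}
\int_{\|y\|\ge T}|f|(1+\|y\|)^{-D-2}d\mu\lesssim(1+T)^{-1/2}\|f\|_{*,\mu}\qquad(T\ge0).
\end{equation}

\begin{lemma}\label{l:cacc}
Let $\mu\in\cN$, $0\in E$, $R\ge1$, and let $f(x)=v\cdot X+a$ satisfy $\|f\|_{*,\mu}\le1$. Then
\[
\cE(f;B(0,R))\lesssim_R1+|v|^2\omega(0,3R)^2.
\]
\end{lemma}

\begin{proof}
Constants in this proof depend on $R$. Let $\phi=\chi_R$, and let $g=f-c$, where $c=\int\phi^2f\,d\mu/\int\phi^2d\mu$. Then $|c|\lesssim1$ and $\|g\|_{*,\mu}\lesssim1$, and $\varphi=\phi^2g$ is a test function with $\|\varphi\|_{L^2(\mu)}\lesssim1$. Put $\psi=\phi g$. We have
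\[
(g(x)-g(y))(\varphi(x)-\varphi(y))=(\psi(x)-\psi(y))^2-g(x)g(y)(\phi(x)-\phi(y))^2.
\]
Insert this in \eqref{e:identity}, applied to $g$ with $s=1$. The term containing $g(x)g(y)$ is $O(1)$, because $\int(\phi(x)-\phi(y))^2P_1(x-y)\,d\mu(y)$ is bounded and is supported in $\{\|x\|\le2R+2\}$. The term $\int g\,L^1_\mu\varphi\,d\mu$ is $O(1)$ by \eqref{e:Ls} and \eqref{e:star}. Also $\iint|\psi(x)-\psi(y)|^2P^1(x-y)\,d\mu\,d\mu\lesssim\|\psi\|_{L^2(\mu)}^2\lesssim1$. Therefore Lemma \ref{l:chain} gives
\[
\cE(\psi)\lesssim1+|v\cdot\bR_\mu(\varphi)|\lesssim1+|v|\,\omega(0,3R)\,\cE(\varphi)^{1/2}.
\]
Since $\varphi=\phi\psi$ and $\phi$ is bounded and Lipschitz, $\cE(\varphi)\lesssim\cE(\psi)+1$. As $\cE(\psi)$ is finite, we may absorb it. Finally, $\psi=f-c$ on $B(0,R)$.
\end{proof}

\subsection{A Liouville theorem}
On $\R^n\times\R$, viewed as a vertical $n$-plane, let
\[
L\varphi(y)=\frac12\int_{\R^{n+1}}\big(2\varphi(y)-\varphi(y+h)-\varphi(y-h)\big)P(h)\,dh.
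\]

\begin{lemma}\label{l:liouville}
Suppose $\int_{\R^{n+1}}f^2(1+\|y\|)^{-D-3}dy<\infty$, and $\int fL\varphi\,dy=0$ for all $\varphi\in C_c^\infty(\R^{n+1})$ with integral zero. Then $f$ is an affine function of the space variables alone.
\end{lemma}

\begin{proof}
Let $\varphi$ be a Schwartz function with integral zero. The contribution of $P_1$ to $L\varphi$ decays rapidly. The contribution of $P^1$ is
\[
\varphi(y)\int P^1-\int\big(P^1(y-x)-P^1(y)\big)\varphi(x)\,dx,
\]
and $|P^1(y-x)-P^1(y)|\lesssim(1+\|x\|)^{D+3}(1+\|y\|)^{-D-2}$. So $(1+\|y\|)^{D+2}|L\varphi(y)|$ is bounded by a Schwartz seminorm of $\varphi$. By \eqref{e:star} and density, $\int fL\varphi\,dy=0$ for all such $\varphi$.

Integrating first in space, we find that the Fourier symbol of $L$ is a positive multiple of
\[
\operatorname{Re}\int_0^\infty\frac{1-\exp(-t(|\xi|^2+i\tau))}{t^{3/2}}\,dt=2\sqrt\pi\operatorname{Re}\,(|\xi|^2+i\tau)^{1/2}.
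\]
This is smooth and positive away from the origin. Hence every $\psi$ with $\widehat\psi\in C_c^\infty(\R^{n+1}\setminus\{0\})$ equals $L\varphi$ for some $\varphi$ as above. Thus $\widehat f$ is supported at the origin, and $f$ is a polynomial. If $f\ne0$ has parabolic degree $q$, with $t$ counted as degree two, then $\int_{B(0,R)}f^2\sim R^{D+2q}$ for large $R$. The integrability assumption forces $q\le1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:improve}}
Suppose the proposition fails for $A=k$, for every $k$. After rescaling, we have $\mu_k\in\cN\cap\cM$ with $\bd(\mu_k,\cF)\le1/k$ and
\begin{equation}\label{e:contra}
\ex_{\mu_k}(0,1/2)^2>\tfrac34\ex_k^2+k^{2D+2}\omega_{\mu_k}(0,k)^2,\qquad\ex_k:=\ex_{\mu_k}(0,1).
\end{equation}
By \eqref{e:step}, $\ex_k>0$ and $\omega_{\mu_k}(0,k)\lesssim k^{-D-1}\ex_k$. So \eqref{e:mono} gives
\begin{equation}\label{e:small}
\omega_{\mu_k}(0,R)/\ex_k\to0\qquad\text{for every }R>0.
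\end{equation}

Write $y=(y',z,t)\in\R^n\times\R^{d-n}\times\R$. After spatial rotations, the plane realizing $\ex_k$ is $\{z=z_k\}$. Along a subsequence, $\mu_k\to\nu\in\cF$, and so $\ex_k\to0$. It follows that $z_k\to0$ and that $\nu=c\,dy'dt$ on $\{z=0\}$. Define the $\R^{d-n}$-valued functions
\[
f_k(y)=(z-z_k)/\ex_k,\qquad\text{so that}\quad\|f_k\|_{*,\mu_k}=1.
\]
Lemma \ref{l:cacc}, applied to each component, and \eqref{e:small} show that
\begin{equation}\label{e:energy}
\sup_k\cE_{\mu_k}(f_k;B(0,R))<\infty\qquad\text{for every }R.
\end{equation}
Along a further subsequence, the measures $f_k\mu_k$ converge. By Cauchy--Schwarz, the limit has the form $f\nu$ with $\|f\|_{*,\nu}\le1$.

\smallskip\noindent\textbf{Claim 1:} $f$ is an affine function of $y'$.

Let $\varphi\in C_c^\infty(\{z=0\})$ have integral zero. Extend it to a function in $C_c^\infty(\R^{d+1})$, and let $\varphi_k$ be as in Lemma \ref{l:conv}. Apply \eqref{e:identity} to $\mu_k$, $\varphi_k$ and each component of $f_k$, with $s\le1$. The left side tends to $0$ by \eqref{e:small}. By Cauchy--Schwarz and \eqref{e:energy}, the first term on the right is at most
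\[
C\Big(\iint|\varphi_k(x)-\varphi_k(y)|^2P_s(x-y)\,d\mu_k\,d\mu_k\Big)^{1/2}\le C's^{1/2},
\]
with $C,C'$ independent of $k$ and $s$. The second term tends to $\int fL^s_\nu\varphi\,d\nu$, by Lemma \ref{l:conv}, \eqref{e:Ls} and \eqref{e:star}. So this integral is $O(s^{1/2})$. Since $P$ is even, $L^s_\nu\varphi\to cL\varphi$ uniformly on the plane as $s\to0$, with equality outside a fixed compact set. Hence $\int fL\varphi=0$, and Lemma \ref{l:liouville} proves the claim.

\smallskip
Regard $f$ as a function on $\R^{d+1}$ depending only on $y'$, and put $g_k=f_k-f$. Then $g_k\mu_k\to0$, and \eqref{e:energy} holds for $g_k$.

\smallskip\noindent\textbf{Claim 2:} $\int_{B(0,R)}|g_k|^2d\mu_k\to0$ for every $R$.

For $s\le1$ and $x\in\supp\mu_k$, let
\[
\bar g_k(x)=\frac{\int\chi_s(x-y)g_k(y)\,d\mu_k(y)}{\int\chi_s(x-y)\,d\mu_k(y)}.
\]
The denominator is $\gtrsim s^D$. For fixed $s$, the numerators are locally equicontinuous in $x$ and tend to $0$. So $\bar g_k\to0$ uniformly on $B(0,R)\cap\supp\mu_k$. By Jensen's inequality,
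\[
\int_{B(0,R)}|g_k-\bar g_k|^2d\mu_k\lesssim s\,\cE_{\mu_k}(g_k;B(0,R+2)).
\]
Let $k\to\infty$ and then $s\to0$ to obtain the claim.

\smallskip
To finish, consider the vertical $n$-plane $V_k=\{z=z_k+\ex_kf(y')\}$. Since $\dist(y,V_k)\le\ex_k|g_k(y)|$,
\[
\frac{\ex_{\mu_k}(0,1/2)^2}{\ex_k^2}\le\frac12\int\frac{|g_k|^2}{(\frac12+\|y\|)^{D+3}}\,d\mu_k.
\]
The integral over $B(0,R)$ tends to $0$ by Claim 2. Since $f$ is affine, $\|f\mathbf 1_{B(0,R)^c}\|_{*,\mu_k}\le CR^{-1/2}$. So the integral over $B(0,R)^c$ is at most
\[
\Big(\frac{1+R}{\frac12+R}\Big)^{D+3}(1+CR^{-1/2})^2.
\]
Letting $k\to\infty$ and then $R\to\infty$, we get $\limsup_k\ex_{\mu_k}(0,1/2)^2/\ex_k^2\le1/2$. This contradicts \eqref{e:contra}.\qed

\section{Constancy of the density}\label{s:density}

To use Proposition \ref{p:improve} we must count the scales at which $\alpha$ is large. In this section we bound this count by the excess. The Riesz transform plays no role here, and $\mu$ is any regular measure with unbounded support.

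\begin{proposition}\label{p:density}
For all $\ve>0$, $x_0\in E$, $R>0$ and $m\ge0$,
\begin{multline*}
\sum_{k=0}^m\mu\big(\{x\in B(x_0,R):\alpha(x,2^{-k}R)>\ve\}\big)\\
\lesssim_\ve R^D+\sum_{k=0}^m\int_{B(x_0,3R)}\ex(x,2^{-k}R)^2d\mu(x).
\end{multline*}
\end{proposition}

\begin{proposition}\label{p:proj}
If $x_0\in E$ and $\int_0^R\int_{B(x_0,3R)}\ex(x,r)^2d\mu(x)\,dr/r\le AR^D$, then $\cL^1(\pi(E\cap B(x_0,3R)))\gtrsim_AR^2$.
\end{proposition}

\subsection{The entropy inequality}
We may assume that $x_0=0$ and $R=1$. Let $\sigma=\mu|_{B(0,2)}$, which has total mass $m_0\sim1$. For $0<r\le1$, put
\[
G_r(X,t)=(2\pi)^{-(d+1)/2}r^{-d-2}\exp\Big(-\frac{|X|^2}{2r^2}-\frac{t^2}{2r^4}\Big),
\]
and let $u=u_r=G_r*\sigma$, $g=\log u$ and $H=-r^2\nabla_X^2g$. Differentiating under the integral shows that $H=\mathrm{Id}-\Sigma$, where $\Sigma=\Sigma(y,r)\ge0$ is the covariance matrix of $X/r$ under the probability measure $G_r(y-x)\,d\sigma(x)/u(y)$. Define
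\[
\Gamma(y,r)=2(r^2\partial_tg)^2+\min_\Pi|H-\Pi|^2.
\]
Here $\Pi$ ranges over the orthogonal projections of $\R^d$ of rank $d-n$, and $|\cdot|$ is the Hilbert--Schmidt norm. The same formula defines $\Gamma$ for any nonzero measure of polynomial growth in place of $\sigma$.

\begin{lemma}\label{l:entropy}
For $0<\rho<1$,
\[
\int_\rho^1\int_{\R^{d+1}}\Gamma u\,dy\frac{dr}r\lesssim1+\int_\rho^1\int_{B(0,3)}\ex(x,r)^2d\mu(x)\frac{dr}r.
\]
\end{lemma}

\begin{proof}
We use the classical formulas for the derivatives of entropy and Fisher information along the heat flow \cite{St,V}, which we recompute for our anisotropic flow. Since $\sigma$ has compact support, $u$ has Gaussian decay and $g$ and its derivatives grow at most polynomially. This justifies the integrations by parts. Put
\[
h=-\int ug\,dy,\qquad I_X=r^2\int u|\nabla_Xg|^2dy,\qquad I_t=r^4\int u(\partial_tg)^2dy.
\]
Then $I_X=\int u\tr H\,dy$, so $0\le I_X\le dm_0$. From $r\partial_ru=r^2\Delta_Xu+2r^4\partial_t^2u$ we get $rh'=I_X+2I_t$. With subscripts denoting partial derivatives, the first variation of $\int ug_i^2$ in the direction $u_{jj}$ is
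\begin{align*}
\int\big(u_{jj}g_i^2+2ug_i(g_{ijj}+2g_jg_{ij})\big)&=-2\int ug_{ij}^2+(-2-2+4)\int ug_ig_jg_{ij}\\
&=-2\int ug_{ij}^2.
\end{align*}
Consequently
\[
rI_X'=2I_X-2\int u|H|^2dy-4r^6\int u|\nabla_X\partial_tg|^2dy,
\]
and so
\begin{equation}\label{e:monotone}
r\big(h-\tfrac12I_X\big)'\ge2I_t+\int u|H|^2dy.
\end{equation}

We have $h(1)\lesssim1$, because $-\log u_1(y)\lesssim1+|y|^2$. The upper growth bound gives $u_\rho\lesssim\rho^{D-d-2}=\rho^{-(d-n)}$, and hence $-h(\rho)\le C+m_0(d-n)\log(1/\rho)$. Integrating \eqref{e:monotone} and using $\int u\,dy=m_0$, we obtain
\[
\int_\rho^1\int u\,\big(2(r^2\partial_tg)^2+|H|^2-(d-n)\big)\,dy\frac{dr}r\le C.
\]
Since $|H-\Pi|^2=|H|^2-(d-n)+2\tr(\Sigma\Pi)$, it remains to show that
\begin{equation}\label{e:var}
\int u\min_\Pi\tr(\Sigma\Pi)\,dy\lesssim\int_{B(0,3)}\ex(z,r)^2d\mu(z).
\end{equation}

Fix $y$, let $x'$ be a point of $\supp\sigma$ nearest to $y$, and let $V$ realize $\ex(x',r)$. Let $\Pi$ be the projection onto the normal space of $V$. A variance is at most the second moment about any point, so
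\[
u(y)\tr(\Sigma\Pi)\le r^{-2}\int\dist(x,V)^2G_r(y-x)\,d\sigma(x).
\]
For $x\in\supp\sigma$ we have $\|y-x'\|\le\|y-x\|$ and $\|x-x'\|\le2\|y-x\|$. Thus
\[
G_r(y-x)\lesssim r^{-d-2}(1+\|y-x'\|/r)^{-d-3}(1+\|x-x'\|/r)^{-D-3}.
\]
Since $\ex(z,r)\sim\ex(x',r)$ for $z\in B(x',r)\subseteq B(0,3)$, it follows that
\begin{align*}
u(y)\tr(\Sigma\Pi)&\lesssim r^{-d-2}(1+\|y-x'\|/r)^{-d-3}\,r^D\ex(x',r)^2\\
&\lesssim\int_{B(0,3)}r^{-d-2}(1+\|y-z\|/r)^{-d-3}\ex(z,r)^2d\mu(z).
\end{align*}
Integrating in $y$ gives \eqref{e:var}.
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{p:density}]
We claim that there is $\kappa=\kappa(\ve)>0$ such that, if $x\in E\cap B(0,1)$, $r\le\kappa$ and $\alpha(x,r)>\ve$, then
\begin{equation}\label{e:detect}
\ex(x,r)^2+r^{-D}\int_{r/2}^r\int_{B(x,r)}\Gamma(y,s)u_s(y)\,dy\frac{ds}s\ge\kappa.
\end{equation}
Granting this, integrate \eqref{e:detect} in $x$ over the set where $\alpha(x,r)>\ve$, use Fubini's theorem, and sum over $r=2^{-k}\le\kappa$ with $k\le m$. Lemma \ref{l:entropy} with $\rho=2^{-m-1}$ gives the required bound. The scales larger than $\kappa$ contribute $O_\ve(1)$.

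Suppose that the claim fails for $\kappa=1/k$, with data $\mu_k,\sigma_k,x_k,r_k$. The left side of \eqref{e:detect} is scale invariant. The measures $(\mu_k)_{x_k,r_k}$ and $(\sigma_k)_{x_k,r_k}$ agree on $B(0,k)$. Along a subsequence they have a common limit $\nu\in\cM$ with $\bd(\nu,\cF)\ge\ve$ and $\ex_\nu(0,1)=0$. So we may assume that $\nu$ is supported in $\{z=0\}$, in the coordinates $(y',z,t)$ of Section \ref{s:improve}. The Gaussian smoothings and their derivatives converge locally uniformly, uniformly for $s\in[1/2,1]$, and the limit is positive. Hence the function $\Gamma(\cdot,1)$ associated with $\nu$ vanishes on $B(0,1)$.

Now $G_1*\nu=\exp(-|z|^2/2)\,w(y',t)$, where $w$ is a constant multiple of the convolution of $\nu$ with the standard Gaussian of $\R^{n+1}$. The function $w$ is positive, bounded and real analytic. The matrix $H$ is block diagonal, with blocks $-\nabla_{y'}^2\log w$ and $\mathrm{Id}_{d-n}$. So $\Gamma=0$ gives $\nabla_{y'}^2\log w=0$ and $\partial_tw=0$ near the origin, and hence everywhere. Being bounded, $w$ is constant. The Fourier transform of the Gaussian has no zeros, so $\nu$ is a multiple of $dy'dt$. This contradicts $\bd(\nu,\cF)\ge\ve$.
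\end{proof}

\begin{proof}[Proof of Proposition \ref{p:proj}]
Let $v_r(t)=\int u_r(X,t)\,dX$. Then $r\partial_rv=2r^4\partial_t^2v$, and by Cauchy--Schwarz,
\[
-r\frac d{dr}\int v\log v\,dt=2r^4\int\frac{(\partial_tv)^2}v\,dt\le2I_t\le\int\Gamma u\,dy.
\]
Since $v_1\lesssim1$, Lemma \ref{l:entropy} shows that $\int v_\rho\log v_\rho\,dt\le C(1+A)$ for all $\rho<1$. Let $U$ be an open set containing the compact set $\pi(\supp\sigma)$, and let $b>0$. Apply the inequality $v\log v\ge av-\exp(a)$ with $a=b\mathbf 1_U(t)-|t|$. As $\int|t|v_\rho\,dt\lesssim1$, we get
\[
b\int_Uv_\rho\,dt\le C'(1+A)+\exp(b)\,\cL^1(U).
\]
The left side tends to $bm_0$ as $\rho\to0$. Choosing $b$ large in terms of $A$ gives $\cL^1(U)\gtrsim_A1$. Take the infimum over $U$.
\end{proof}

\section{Proof of the main estimate}\label{s:sum}

In this section we prove Theorem \ref{t:estimate}. Fix $\mu\in\cN$. If the excess vanishes at one point and scale, then it vanishes identically, so we assume that it is positive. Let $A$ be as in Proposition \ref{p:improve} and write $\omega(Q)=\omega(x_Q,2A\ell(Q))$. Call $(x,r)$ \emph{bad} if $\alpha(x,r)>1/A$. Given an integer $N\ge1$, a cube $Q$ and $x\in Q$, let $Q(x)$ be the cube of $\cD_N(Q)$ containing $x$, and let
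\[
b_Q(x)=\#\{0\le k<N:(x,2^{-k}\ell(Q))\text{ is bad}\}.
\]

\subsection{Decay on average}
The excess may grow at bad scales. We first show that a small power of it still decays on average.

\begin{lemma}\label{l:drift}
There are $N\ge1$ and $\kappa,\delta,p\in(0,1)$ such that the following holds for every cube $Q$ with $\omega(Q)\le\kappa\,\ex(Q)$.
\begin{enumerate}
\item If $x\in Q$ and $b_Q(x)=0$, then $\ex(Q(x))^2\le\frac12\ex(Q)^2$.
\item If $\ex(Q)\le\delta$, then $\int_Q\ex(Q(x))^pd\mu(x)\le(1-p/2)\,\ex(Q)^p\mu(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in Q$ and $r_k=2^{-k}\ell(Q)$. For $0\le k<N$, \eqref{e:mono} and \eqref{e:step} give $\omega(x,Ar_k)\lesssim_N\omega(Q)$ and $\ex(Q)\lesssim_N\ex(x,r_k)$. So, if $\kappa$ is small in terms of $N$, Proposition \ref{p:improve} yields
\[
\ex(x,r_{k+1})^2\le\tfrac78\ex(x,r_k)^2\qquad\text{unless $(x,r_k)$ is bad}.
\]
At bad scales we use \eqref{e:step}. Thus $Z(x)=\log\big(\ex(Q(x))/\ex(Q)\big)$ satisfies
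\begin{equation}\label{e:Z}
Z(x)\le C_2-cN+C_2b_Q(x),\qquad|Z(x)|\le C_2N,
\end{equation}
where $c=\frac12\log\frac87$ and $C_2\ge1$ is independent of $N$. By Proposition \ref{p:density} and \eqref{e:step},
\[
\int_Qb_Q\,d\mu\le C_3\big(1+N2^{(D+2)N}\ex(Q)^2\big)\mu(Q),
\]
with $C_3$ independent of $N$. Choose $N$ with $cN\ge C_2(1+2C_3)+1$. Then fix $\kappa$ as above, and choose $\delta$ with $N2^{(D+2)N}\delta^2\le1$.

If $b_Q(x)=0$, then $Z(x)\le-1$, which gives (1). If $\ex(Q)\le\delta$, then the average of $b_Q$ over $Q$ is at most $2C_3$, so the average of $Z$ is at most $-1$. Let $p=\frac12(C_2N)^{-2}$. Then $|pZ|\le1$, and
\[
\exp(pZ)\le1+pZ+p^2Z^2\le1+pZ+p/2.
\]
Averaging over $Q$ proves (2).
\end{proof}

\subsection{A Lyapunov function}
Fix $N,\kappa,\delta,p$ as in Lemma \ref{l:drift}. For each cube $Q$ we define a partition $\Next(Q)$ of $Q$. If $\ex(Q)\le\delta$, let $\Next(Q)=\cD_N(Q)$. If $\ex(Q)>\delta$, use Proposition \ref{p:flat} to choose $1\le j\le M(\delta/2)$ such that $\cD_j(Q)$ contains a cube of excess at most $\delta/2$, and let $\Next(Q)=\cD_j(Q)$. In this second case we redefine $b_Q$ to be $0$.

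Let $\eta\in(0,\delta)$, to be chosen last, and put
\[
\Phi(Q)=\min\{\eta^{p-2}\ex(Q)^2,\ \ex(Q)^p,\ \delta^p\}.
\]
The three expressions realize the minimum when $\ex(Q)\le\eta$, when $\eta\le\ex(Q)\le\delta$, and when $\ex(Q)\ge\delta$, respectively. In the rest of this section, constants do not depend on $\eta$ unless this is indicated. Since $\ex\lesssim1$, we have
\begin{equation}\label{e:Phi}
\ex(Q)^2\lesssim\Phi(Q)\le1.
\end{equation}

\begin{lemma}\label{l:lyap}
There are $\theta<1$ and $C$, independent of $\eta$, such that for every $Q$,
\begin{multline*}
\sum_{Q'\in\Next(Q)}\Phi(Q')\mu(Q')\\
\le\theta\,\Phi(Q)\mu(Q)+C\eta^{p-2}\omega(Q)^2\mu(Q)+C\eta^p\int_Qb_Q\,d\mu.
\end{multline*}
\end{lemma}

\begin{proof}
Suppose first that $\ex(Q)>\delta$, so that $\Phi(Q)=\delta^p$. Every $Q'\in\Next(Q)$ has $\Phi(Q')\le\delta^p$. One of them has $\Phi(Q')\le2^{-p}\delta^p$ and $\mu(Q')\gtrsim\mu(Q)$. So the first term on the right suffices.

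Now let $\ex(Q)\le\delta$, and note that $\ex(Q')\lesssim\ex(Q)$ for $Q'\in\Next(Q)$. There are three cases.
\begin{itemize}
\item If $\omega(Q)>\kappa\,\ex(Q)$, then $\Phi(Q')\le\eta^{p-2}\ex(Q')^2\lesssim\eta^{p-2}\omega(Q)^2$, and the second term suffices.
\item If $\omega(Q)\le\kappa\,\ex(Q)$ and $\ex(Q)\ge\eta$, then $\Phi(Q)=\ex(Q)^p$ and $\Phi(Q')\le\ex(Q')^p$. We apply Lemma \ref{l:drift}(2).
\item If $\omega(Q)\le\kappa\,\ex(Q)$ and $\ex(Q)<\eta$, then $\Phi(Q)=\eta^{p-2}\ex(Q)^2$. Where $b_Q(x)=0$, Lemma \ref{l:drift}(1) gives $\Phi(Q(x))\le\frac12\Phi(Q)$. Where $b_Q(x)\ge1$, we have $\Phi(Q(x))\le\ex(Q(x))^p\lesssim\eta^pb_Q(x)$. We integrate over $x\in Q$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:estimate}]
For $m\ge0$, let
\[
S_m=\sup_{Q_0}\frac1{\mu(Q_0)}\sum_{k=0}^m\sum_{Q\in\cD_k(Q_0)}\ex(Q)^2\mu(Q).
\]
This is finite, since $\ex\lesssim1$. Fix $Q_0$. Let $\cT$ be the finite family of cubes which are obtained from $Q_0$ by applying $\Next$ zero or more times, and which have side length at least $2^{-m}\ell(Q_0)$.

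For a given $x$, the functions $b_Q(x)$, $Q\in\cT$, count bad scales in disjoint ranges. The ball $B(x_{Q_0},3\ell(Q_0))$ meets boundedly many cubes of the generation of $Q_0$. So Proposition \ref{p:density} gives
\begin{align*}
\sum_{Q\in\cT}\int_Qb_Q\,d\mu&\le\sum_{k=0}^{m+N}\mu\big(\{x\in Q_0:(x,2^{-k}\ell(Q_0))\text{ is bad}\}\big)\\
&\lesssim(1+S_m)\mu(Q_0),
\end{align*}
where the last $N$ terms were estimated trivially. Each cube of $\cT$ other than $Q_0$ belongs to $\Next(Q)$ for exactly one $Q\in\cT$. Summing Lemma \ref{l:lyap} over $\cT$ and using Proposition \ref{p:osc}, we obtain
\[
(1-\theta)\sum_{Q\in\cT}\Phi(Q)\mu(Q)\lesssim\big(1+\eta^{p-2}+\eta^p(1+S_m)\big)\mu(Q_0).
\]
Every cube of $\cD_k(Q_0)$, $k\le m$, lies fewer than $\max\{N,M(\delta/2)\}$ generations below some cube of $\cT$, and has comparable excess. By \eqref{e:Phi}, it follows that
\[
S_m\le C_4\big(\eta^{p-2}+\eta^pS_m\big),
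\]
with $C_4$ independent of $\eta$ and $m$. Choose $\eta$ so that $C_4\eta^p\le1/2$. Then $S_m\le2C_4\eta^{p-2}$ for all $m$, which proves the theorem.
\end{proof}

\section{Applications to the parabolic David--Semmes problem}\label{s:final}

We now allow $E=\supp\mu$ to be bounded.

\subsection{Proofs of Theorem \ref{t:main} and Corollary \ref{c:main}}

\begin{lemma}\label{l:easy}
Let $\mu$ be regular. If $E$ has big projections onto the time axis, or satisfies the WGL or the BAUP, then no weak tangent of $\mu$ is degenerate.
\end{lemma}

\begin{proof}
Suppose that $\nu=\lim\mu_{x_k,r_k}$ is degenerate. By Lemma \ref{l:deg}, the compact set $\pi(\supp\nu\cap\overline{B(0,1)})$ has open neighborhoods of arbitrarily small measure. Each of them contains $\pi(\supp\mu_{x_k,r_k}\cap B(0,1))$ for large $k$. So $E$ does not have big projections.

Assume the WGL or the BAUP. By Lemma \ref{l:avoid}, for each $j$ there is a pair $(y_j,s_j)$ outside the exceptional set for $\ve=1/j$, with $s_j/\diam E\le1/j$ and $\bd(\mu_{y_j,s_j},\cZ)\le1/j$. A subsequence of $\mu_{y_j,s_j}$ converges to some $\nu'\in\cZ$. Under the WGL, $\beta_{\nu'}(0,1)=0$. Under the BAUP, $\supp\nu'$ contains the segment $\{0\}\times[-1/4,1/4]$. Both conclusions contradict Lemma \ref{l:deg}.
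\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Condition (1) implies the WGL by Chebyshev's inequality. So each of (1) and (2) implies (3), by Lemma \ref{l:easy}.

Assume (3), and suppose first that $E$ is unbounded. The weak tangents of $\mu$ form a compact set which contains every $\mu_{x,r}$ and is disjoint from the compact set $\cZ$. Hence $\mu\in\cN(C_0,C_1,\lambda)$ for some $\lambda>0$. Theorem \ref{t:estimate} shows that \eqref{e:PUR} holds with $\ex$ in place of $\beta_\mu$. This gives (1), and by Proposition \ref{p:proj} it gives (2).

If $E$ is bounded, choose a vertical $n$-plane $V$ with $\dist(V,E)=\diam E$. Let $\tilde\mu$ be the sum of $\mu$ and Lebesgue measure on $V$. Then $\tilde\mu$ is regular and has unbounded support. The operator $\mathcal R$ is bounded on each of the two summands, and its kernel is square integrable on $E\times V$ and on $V\times E$. So $\mathcal R$ is bounded on $L^2(\tilde\mu)$. A weak tangent of $\tilde\mu$ either contains a vertical plane in its support, or is a weak tangent of $\mu$. In neither case is it degenerate. Thus $\tilde\mu$ satisfies (1) and (2). So does $\mu$, because balls centered on $E$ of radius less than $\diam E$ do not meet $V$.
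\end{proof}

Corollary \ref{c:main} follows from Theorem \ref{t:main} and Lemma \ref{l:easy}. Indeed, a $\Lip(1,1/2)$ graph with constant $L$ has big projections: its intersection with a ball $B(x,r)$ centered on it contains points at all times within $r^2/(1+L)^2$ of $t_x$.

\subsection{Proof of Theorem \ref{t:HSDC}}
Let $d-n\le2$, and suppose that $\mu$ has a degenerate weak tangent $\nu$. We claim that some weak tangent is a product measure. This is clear unless $\nu$ is supported in a time slice. In that case regularity forces $d\ge D$, so $d=D$ and $\nu=g\,\cL^d\times\delta_0$ with $g$ bounded. At a Lebesgue point where $g>0$, the tangent measure of $\nu$ is $c\,\cL^d\times\delta_0$. This proves the claim.

Translates and rescalings of a product measure are product measures. So Lemma \ref{l:avoid} shows that the exceptional set in Definition \ref{d:HSDC} is not a Carleson set, for any $\ve>0$. Thus the $\ve$-HSDC implies condition (3) of Theorem \ref{t:main}, and the first part of the theorem follows.

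Now let $d-n\ge3$, so that $\theta=2^{-d/D}<1/2$. Let $C_\theta\subseteq[0,1]$ be the Cantor set generated by $x\mapsto\theta x$ and $x\mapsto1-\theta+\theta x$. Put
\[
\mathcal C=\bigcup_{j\ge0}\theta^{-j}(C_\theta)^d\subseteq\R^d,\qquad\mu=\cH^D|_{\mathcal C}\times\delta_0.
\]
This measure is regular with unbounded support, and $\mathcal R_\ve=0$ on $L^2(\mu)$. It is degenerate, so by Lemma \ref{l:easy} it is not parabolic uniformly rectifiable.

To check the HSDC, fix $(x,r)$ and let $\nu$ be any measure invariant under translations in a spatial unit direction $v$. By the construction of $\mathcal C$, there is a compact set $S\subseteq\supp\mu_{x,r}\cap B(0,1/4)$ which contains $0$ and lies at distance at least $c$ from the rest of the support. Here $c\in(0,1/4)$ depends only on $d$ and $n$. Let $z=(Z,0)\in S$ maximize $v\cdot Z$, and put
\[
f(y)=(c/4-\|y-z\|)_+,\qquad\tilde f(y)=f\big(y-(cv/2,0)\big).
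\]
Both functions are $1$-Lipschitz and supported in $B(0,1)$, and they have the same $\nu$-integral. The support of $\tilde f$ misses $S$ by the choice of $z$, and it lies within $3c/4$ of $z$. So $\int\tilde f\,d\mu_{x,r}=0$, whereas $\int f\,d\mu_{x,r}\gtrsim1$. Hence $F_1(\mu_{x,r},\nu)\gtrsim1$. For small $\ve$, the exceptional set in Definition \ref{d:HSDC} is therefore empty.\qed

\subsection{Proof of Theorem \ref{t:pointwise}}
The statement concerns small scales, so after adding a plane as above we may assume that $E$ is unbounded. If the square function is finite at $x$, then $\beta_\mu(x,r)\to0$ as $r\to0$. By Lemma \ref{l:deg}, no tangent measure at $x$ is then degenerate.

Conversely, if no tangent measure at $x$ is degenerate, then $x$ lies in one of the compact sets
\[
F=\{x\in E:\|x\|\le j,\ \bd(\mu_{x,r},\cZ)\ge1/j\text{ for all }r\le1/j\},\qquad j\ge1.
\]
Fix a nonempty $F$. We must show that the square function is finite $\mu$-a.e.\ on $F$. As in \cite{Pa,NTV2}, we replace $E\setminus F$ by pieces of planes.

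Choose a maximal family of points $z_i\in E\setminus F$ such that, with $r_i=\dist(z_i,F)/100$ and $B_i=B(z_i,r_i)$, the balls $4B_i$ are disjoint. Then the balls $10B_i$ cover $E\setminus F$. Let $\sigma_i$ be Lebesgue measure on a vertical $n$-plane through $z_i=(Z_i,t_i)$, restricted to the cylinder $\{|X-Z_i|\le r_i/4,\ |t-t_i|\le r_i^2/4\}\subseteq B_i$. Put
\[
\tilde\mu=\mu|_F+\sum_i\sigma_i.
\]
We have $\sigma_i(B_i)\sim\mu(B_i)\sim\mu(10B_i)\sim r_i^D$. If $x\in F$ and $10B_i$ meets $B(x,r)$, then $10B_i\subseteq B(x,2r)$. It follows that $\tilde\mu(B(x,r))\sim r^D$ for $x\in F$. For $x\in\supp\sigma_i$, the same is clear when $r\le r_i$. It follows for $r\ge300r_i$ by comparison with balls centered on $F$, and for the remaining $r$ by monotonicity. So $\tilde\mu$ is regular.

\begin{lemma}
$\mathcal R$ is bounded on $L^2(\tilde\mu)$.
\end{lemma}

\begin{proof}
By Schur's test we may use the truncated kernels $k=(1-\chi_\ve)K_n$, which satisfy the size and smoothness bounds uniformly in $\ve$. Let $f,g\in L^2(\tilde\mu)$ have compact support. Define $\hat f=f$ on $F$, $\hat f=\mu(B_i)^{-1}\int f\,d\sigma_i$ on $B_i$, and $\hat f=0$ elsewhere, and define $\hat g$ likewise. Then $\|\hat f\|_{L^2(\mu)}\lesssim\|f\|_{L^2(\tilde\mu)}$. So it suffices to bound
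\[
\iint k(x-y)f(y)g(x)\,d\tilde\mu\,d\tilde\mu-\iint k(x-y)\hat f(y)\hat g(x)\,d\mu\,d\mu.
\]
Decompose both variables according to the pieces $F$ and $B_i$. The terms on $F\times F$ cancel. The terms on $B_i\times B_i$ are $O(\|f\|_{L^2(\sigma_i)}\|g\|_{L^2(\sigma_i)})$, because $\mathcal R$ is bounded on planes and on $L^2(\mu)$.

For pairs of distinct pieces, replace one factor at a time. The measure $f\sigma_i-\hat f\mu|_{B_i}$ has total mass zero, and all other pieces lie outside $4B_i$. So the total error is bounded by a multiple of
\[
\sum_im_i\int|f|\,d\sigma_i,\qquad m_i=\int_{(4B_i)^c}\frac{r_i}{\|x-z_i\|^{D+1}}\big(|g|\,d\tilde\mu+|\hat g|\,d\mu\big),
\]
plus the same sum with $f$ and $g$ exchanged. In terms of Hardy--Littlewood maximal functions, $m_i\lesssim\inf_{\supp\sigma_i}M_{\tilde\mu}g+\inf_{E\cap B_i}M_\mu\hat g$. Hence $\sum_im_i^2r_i^D\lesssim\|g\|_{L^2(\tilde\mu)}^2$, and Cauchy--Schwarz finishes the proof.
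\end{proof}

\begin{lemma}
No weak tangent of $\tilde\mu$ is degenerate.
\end{lemma}

\begin{proof}
Suppose that $\tilde\nu=\lim\tilde\mu_{y_k,s_k}$ is degenerate. By Lemma \ref{l:deg}, its support contains no segment parallel to the time axis. Then $\dist(y_k,F)=o(s_k)$. Otherwise, along a subsequence, $y_k\in\supp\sigma_i$ with $r_i\gtrsim s_k$, and $\sigma_i$ would produce such a segment. So we may assume that $y_k\in F$. For the same reason, for each $R$, the radii $r_i$ with $10B_i\cap B(y_k,Rs_k)\ne\emptyset$ are uniformly $o(s_k)$. Thus every point of $E\cup\supp\tilde\mu$ in $B(y_k,Rs_k)$ is within $o(s_k)$ of $F$. Since $F$ is bounded and $E$ is unbounded and regular, this forces $s_k\to0$.

Along a subsequence, $\mu_{y_k,s_k}\to\nu$. The supports of $\nu$ and $\tilde\nu$ both equal the limit of the rescaled copies of $F$. So either $\nu$ is supported in a time slice or Lemma \ref{l:product} applies, and in both cases $\nu$ has a degenerate weak tangent. On the other hand, each $\nu_{y,s}$ with $y\in\supp\nu$ is a limit of measures $\mu_{x,r}$ with $x\in F$ and $r\to0$. Hence $\bd(\nu_{y,s},\cZ)\ge1/j$, a contradiction.
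\end{proof}

By Theorem \ref{t:main}, $\tilde\mu$ is parabolic uniformly rectifiable. For any vertical $n$-plane $V$ and any $y\in10B_i$, we have $\dist(y,V)^2\lesssim r_i^2+r_i^{-D}\int\dist(\cdot,V)^2d\sigma_i$. Therefore, for $x\in F$,
\[
\beta_\mu(x,r)^2\lesssim\beta_{\tilde\mu}(x,2r)^2+r^{-D-2}\sum_{i:\,10B_i\subseteq B(x,2r)}r_i^{D+2}.
\]
Integrate over $F\times(0,1)$ with respect to $d\mu(x)\,dr/r$. The first term has a finite integral by \eqref{e:PUR} for $\tilde\mu$. By Fubini's theorem, the second contributes at most a multiple of
\[
\sum_{i:\,\dist(z_i,F)\le2}r_i^{D+2}\int_{r_i}^\infty\frac{dr}{r^3}\lesssim\sum_{i:\,\dist(z_i,F)\le2}\mu(B_i)<\infty.
\]
So the square function is finite $\mu$-a.e.\ on $F$, and Theorem \ref{t:pointwise} is proved.\qed

\end{document}
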